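\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{examples*}{Examples}
\numberwithin{equation}{section}

\DeclareMathOperator{\Flag}{Flag}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\newcommand{\Sym}{\mathrm{S}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
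\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\la}{\lambda}

\title[Optimal degree bounds for Schur powers of cotangent bundles]
{Optimal degree bounds for the ampleness of\\ Schur powers of cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Etesse, a Schur power with $k$ rows of the cotangent bundle of a
generic complete intersection of codimension $c\geq N/(k+1)$ in an $N$-fold is ample,
once the degrees exceed a bound that is more than exponential in $N$. We prove the
same statement with an explicit polynomial bound. In projective space, we determine
the best possible bound up to an absolute constant factor, for every dimension,
codimension and partition. When the excess $c(k+1)-N$ is fixed, we also find its
exact asymptotics, which is governed by the first zero of a Bessel function.
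\end{abstract}

\maketitle

\section*{Introduction}

Debarre conjectured in~\cite{Deb} that the intersection of $c\geq N/2$ generic
hypersurfaces of large degrees in $\PP^N$ has ample cotangent bundle. This was proved
by Xie~\cite{Xie}, for degrees at least $N^{N^2}$, and by
Brotbek--Darondeau~\cite{BD}, whose argument was made effective by Deng~\cite{Deng},
with the bound $16c^2(2N)^{2N+2c}$. Much smaller bounds are known for surfaces
(Brotbek~\cite{Bro}) and in large codimension: Coskun and Riedl~\cite{CR} obtain a
bound quadratic in the dimension $n=N-c$ when $c\geq 2n-2$.

Etesse~\cite{Ete} extended the theorem to the Schur power $\Sym^\la\Omega_X$ attached
to a partition $\la=(\la_1\geq\dots\geq\la_k>0)$. He showed that it is ample for a
generic complete intersection with $c(k+1)\geq N$ and degrees at least
\[
\Big(1+2c\,\frac{|\la|+\la_1}{\gcd(\la_1,\dots,\la_k)}
\big(N+k(N-k)\big)^{c(k+1)}\Big)^2,
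\]
and he observed that in $\PP^N$ the condition on the codimension cannot be weakened.
Our subject is the other hypothesis: how large do the degrees have to be?

\subsubsection*{Main new results}
We always assume that $k\leq n=N-c$, since otherwise $\Sym^\la\Omega_X=0$. We put
\[
s=c(k+1)-N=ck-n,\qquad |\la|=\sum_{i=1}^k\la_i,\qquad
H=H(\la)=\sum_{i=1}^k\frac1{\la_i},
\]
and we call $s$ the \emph{excess}.

\begin{mainthm}
Let $M$ be a smooth projective variety of dimension $N$ over an algebraically closed
field of characteristic zero, and let $\OO_M(1)$ be very ample. Let $\la$ be a
partition with $k$ parts, and assume that $s\geq0$. If
\[
d_1,\dots,d_c\ \geq\ 800\,\Delta(\la),\qquad\text{where}\quad
\Delta(\la)=\frac{c\,N\,|\la|\,H(\la)}{(s+1)^2},
\]
then $\Sym^\la\Omega_X$ is ample for the intersection $X$ of generic members of
$|\OO_M(d_1)|,\dots,|\OO_M(d_c)|$.
\end{mainthm}

\begin{examples*}\mbox{}
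\begin{enumerate}
\item For $\bigwedge^k\Omega_X$ the bound is $800\,ck^2N/(s+1)^2$, which never
exceeds $800\,kN^2$. For $N=5$ and $c=k=2$ it equals $8000$, against $6\cdot10^{16}$
in~\cite{Ete}.
\item For $\Omega_X$ the bound is $800\,cN/(c-n+1)^2$. Thus, as soon as
$c\geq(1+\varepsilon)n$, a degree depending only on $\varepsilon$ is enough. (For
small $n$, the bounds of~\cite{Bro,CR} are numerically better where they apply.)
\end{enumerate}
\end{examples*}

For $s\geq0$, let $d(N,c,\la)$ be the optimal bound in projective space: the least
integer $d\geq1$ such that, for all $d_1,\dots,d_c\geq d$, the generic complete
intersection of these degrees in $\PP^N$ has $\Sym^\la\Omega_X$ ample. To describe it,
let $\ell_1\geq\dots\geq\ell_{ck}$ be the list of the parts of $\la$, each repeated
$c$ times, and put
\[
R=\frac1{\ell_1}+\dots+\frac1{\ell_n},\qquad
\Sigma=\sum_{p=1}^{s+1}\min\Big(\ell_{n+p-1},\frac pR\Big),\qquad
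D(\la)=\frac{N|\la|}{\Sigma}.
\]

\begin{thmA}
The Main Theorem also holds with $7200\,D(\la)$ in place of $800\,\Delta(\la)$.
There is an absolute constant $\varepsilon_0>0$ such that, for all $N$, all $c\geq2$
and all $\la$ with $s\geq0$,
\[
\varepsilon_0\,D(\la)\ \leq\ d(N,c,\la)\ \leq\ 7201\,D(\la).
\]
\end{thmA}

When $\la_1/\la_k$ is bounded, $D(\la)$ and $\Delta(\la)$ are both comparable to
$ck^2N/(s+1)^2$. In particular, for exterior powers the Main Theorem is optimal up to
the value of the constant $800$, in the whole range $c\geq2$. The case $c=1$ is
elementary, and is treated in Remark~\ref{rem:hyp}. When the excess is fixed, the
constant can be found as well.

\begin{thmB}
Fix $s\geq0$, and let $j_s$ be the first positive zero of the Bessel function $J_s$.
Along any sequence of triples $(N,c,\la)$ of excess $s$ with $c\geq2$ and
$c\,\la_kH(\la)\to\infty$, one has
\[
d(N,c,\la)\ \sim\ \frac{4}{j_s^2}\;c\,(N-k)\,|\la|\,H(\la).
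\]
\end{thmB}

The last hypothesis holds whenever $c\to\infty$. For exterior powers it only says that
$N\to\infty$. For instance, if $X\subset\PP^{2m}$ has codimension $2$, the optimal
bound for $\bigwedge^{m-1}\Omega_X$ is asymptotic to $8m^3/j_0^2$. We do not determine
the integer $d(N,c,\la)$ itself, nor the sharp constant when $s$ is unbounded.

\subsubsection*{Key arguments of the proof.}
We keep from~\cite{Ete} the reduction to a line bundle on a flag bundle, which rests
on a theorem of Laytimi and Nahm~\cite{LN}. We use no special equations. Instead, we
differentiate sections with respect to the parameters of the equations. This idea goes
back to Clemens, Ein, Voisin~\cite{Voi} and Siu~\cite{Siu}, and in another context to
Ein--K\"uchle--Lazarsfeld~\cite{EKL}. Brotbek~\cite{Bro} used it to prove ampleness
outside a subset of codimension two. To get rid of the whole base locus, we construct
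the sections over a linear system of equations which is so large that, at any given
point, one of its members exhibits the bad behaviour to be excluded. The number of
derivatives needed is then at most the degree of the section in the parameters. This
use of a larger family is in the spirit of the Grassmannian technique of Riedl and
Yang~\cite{RY}, which was applied to ampleness in~\cite{CR}.

The sections come from Demailly's holomorphic Morse inequalities~\cite{Dem85},
averaged over Gaussian equations. The factor $(s+1)^2$ reflects the smallest singular
value of a rectangular Gaussian matrix. Probabilistic estimates of Morse integrals
appear in~\cite{Dem11}, and the curvature of random complete intersections is studied
in~\cite{AG}.

\subsubsection*{Plan of the paper.}
Section~\ref{se:flag} sets up the flag bundles. Section~\ref{se:outline} explains the
strategy, and Section~\ref{se:proof} proves the Main Theorem. Theorems~A and~B are
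proved in Section~\ref{se:opt}. Section~\ref{se:hyp} deals with $k$-hyperbolicity.

\section{Ampleness, Schur bundles and flag bundles}\label{se:flag}

\subsection{Conventions}
The equations for which $X$ is smooth and $\Sym^\la\Omega_X$ is ample form a Zariski
open set, compatible with extension of the base field. By the Lefschetz principle we
may work over $\C$, and it is enough to treat very general equations in some linear
subsystem.

Varieties and curves are irreducible, $\PP(\cdot)$ denotes the space of lines, and
$\Q$-line bundles are written additively. We use $\Q$-twisted bundles
$\mathcal F\langle B\rangle$ as in~\cite[\S6.2]{Laz}. Nefness of such bundles is
preserved by quotients, extensions, tensor products and symmetric powers. The $m$th
elementary symmetric function is denoted by $e_m$.

\subsection{Schur bundles and flag bundles}
Let $\mathcal F$ be a vector bundle. We write $\Flag_\la(\mathcal F)$ for the bundle
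of flags $(U_j)$ in $\mathcal F$, where $\dim U_j=j$ and $j$ runs over the indices
with $\la_j>\la_{j+1}$ (here $\la_{k+1}=0$). It carries the line bundle
$\mathcal L_\la=\sum_j(\la_j-\la_{j+1})\det U_j^\vee$. We say that $\la'$
\emph{dominates} $\la$ if
$(\la'_1+\dots+\la'_i)/|\la'|\geq(\la_1+\dots+\la_i)/|\la|$ for all $i$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.3]{LN}}]\label{thm:LN}
The bundle $\Sym^\la\mathcal F^\vee$ is ample if and only if $\mathcal L_\la$ is ample
on $\Flag_\la(\mathcal F)$. If $\la'$ dominates $\la$ and $\Sym^{\la'}\mathcal F^\vee$
is ample, then so is $\Sym^\la\mathcal F^\vee$.
\end{theorem}

Dominance and $\Delta$ are invariant under scaling, so we may use partitions with
rational parts when applying the second assertion.

\subsection{Embedded flag bundles}\label{sse:emb}
Embed $M$ in $\PP(V)$ by a subsystem of $|\OO_M(1)|$, with $\dim V\leq2N+2$. Let $h$
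be the hyperplane class and $Q=V/\OO(-1)$. Put
\[
r=k+1,\qquad\rho=cr=N+s,\qquad\delta_i=d_i-1,\qquad\delta=\min_i\delta_i\geq1 .
\]
Let $Y$ be the variety of flags $(S_{j+1})$ in $V$, with $\dim S_{j+1}=j+1$ and $j$ as
above. Write $S=S_r$ for the largest subspace, and
\[
\sigma=\sum_j(\la_j-\la_{j+1})\det S_{j+1}^\vee .
\]
Then $\sigma$ is ample on $Y$, and $\sigma-\la_k\det S^\vee$ is nef. A tangent
$j$-plane $U_j$ at $x\in M$ is of the form $\Hom(x,S_{j+1}/x)$. This gives an embedding
\[
G=\Flag_\la(T_M)\subset M\times Y,\qquad\text{with}\quad
\mathcal L_\la=\sigma-(|\la|+\la_1)h\quad\text{and}\quad\dim G\leq rN-1 .
\]

On $\PP(V)\times Y$, consider the bundle $E=\bigoplus_iS^\vee(\delta_i)$ of rank
$\rho$, and its spaces of sections
\[
W=\bigoplus_i\Sym^{d_i}V^\vee\ \subset\
\widetilde W=\bigoplus_iV^\vee\otimes\Sym^{\delta_i}V^\vee ,
\]
the inclusion being $(F_i)\mapsto(dF_i)$. Both spaces generate $E$. If $w\in W$
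defines a smooth complete intersection $X\subset M$, then by Euler's formula its zero
locus in $G$ is $\Flag_\la(T_X)$. Let $\KK=\ker(W\otimes\OO\to E)$.

\begin{lemma}\label{lem:K}
Let $C$ be a curve mapping to $\PP(V)\times Y$, with
$\sigma\cdot C\leq\la_k\delta\,h\cdot C$. If $\beta\geq0$ and
$Q^\vee\langle\beta h\rangle$ is nef on $C$, then so is $\KK\langle2\beta h\rangle$.
One can always take $\beta=1$.
\end{lemma}

\begin{proof}
There is an exact sequence
$0\to\KK_2\to\KK\to\bigoplus_i(V/S)^\vee(\delta_i)\to0$, where $\KK_2$ consists of
the forms that are singular at $x$. The bundle $\KK_2$ is a quotient of
$\bigoplus_i\Sym^2Q^\vee\otimes\Sym^{d_i-2}V^\vee$, so $\KK_2\langle2\beta h\rangle$
is nef on $C$. The bundle $(V/S)^\vee\otimes\det S^\vee$ is an exterior power of
$V/S$, so it is globally generated. Since $\det S^\vee\cdot C\leq\delta\,h\cdot C$,
the last term of the sequence is nef on $C$. Finally, $Q^\vee(1)$ is globally
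generated.
\end{proof}

\section{Outline of the proof}\label{se:outline}

\subsection{Setting and notation}\label{sse:setting}
The following notation makes sense for any projective variety $G$ and any bundle $E$ of
rank $\rho$ on $G$ generated by a vector space $W$. Let $\KK$ be the kernel of
$W\otimes\OO\to E$, and let $Z_w\subset G$ be the zero locus of $w\in W$. For a
subvariety $G_0\subset G$ and a tuple $\ww=(w_0,\dots,w_q)\in W^{q+1}$, put
\[
Z_\ww(G_0)=\Big\{(z,[y])\in G_0\times\PP^q\ :\ \sum y_iw_i(z)=0\Big\},
\]
with its reduced structure. Let $\eta$ be the hyperplane class of $\PP^q$. If
$q\geq\dim G_0+\rho$, the tuples generating $E|_{G_0}$ form a dense open set
$\mathcal U(G_0)$. Over this set, the $Z_\ww(G_0)$ form a flat family of projective
bundles over $G_0$.

\begin{definition}
Let $L$ be a $\Q$-line bundle on $G$ and $\mu\in\Q_{>0}$. We say that $L+\mu\eta$ is
\emph{effective over $G_0$} if some positive multiple of it has a nonzero section on
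$Z_\ww(G_0)$ for every $\ww\in\mathcal U(G_0)$.
\end{definition}

If this fails, then by semicontinuity the tuples for which some multiple has a section
form a countable union of proper closed subsets of $\mathcal U(G_0)$. Note also that
the property passes from $W$ to any subspace of $W$ that generates $E$.

\subsection{The three steps}
We first show that if $L+\mu\eta$ is effective over every subvariety of $G$, then
$L+\mu B$ has nonnegative degree on the curves of a very general $Z_w$, where $B$ is a
twist making $\KK$ nef on these curves. By Lemma~\ref{lem:K}, we can take $B=2h$ for
the curves that matter.

Next, we replace $W$ by $\widetilde W$. This larger space is preserved by $\GL(V)$
acting on the factor $Y$ alone. We can therefore move $G_0$, and reduce to a model
situation where $G_0=M_0\times Y$ for a subvariety $M_0\subset M$.

Finally, in the model situation, we prove that $\sigma-th+\mu\eta$ is big when $\mu$
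is of the order of $|\la|$ and $t$ is at most a small multiple of
$\delta(s+1)^2/(cNH)$. It remains to choose $\delta$ so that $t-2\mu>|\la|+\la_1$.

\section{Proof of the main theorem}\label{se:proof}

\subsection{Differentiating in the parameters}
Here and in Section~\ref{sse:move}, the triple $(G,E,W)$ is arbitrary, as in
Section~\ref{sse:setting}.

\begin{proposition}\label{prop:diff}
Let $q=\dim G+\rho$, let $B$ be a nef $\Q$-line bundle on $G$, and let $\mathcal C$ be
a set of numerical classes of curves in $G$. Assume that:
\begin{enumerate}
\item $L+\mu\eta$ is effective over every subvariety of $G$;
\item for very general $w$, the bundle $\KK\langle B\rangle$ is nef on every curve of
$Z_w$ whose class is in $\mathcal C$.
\end{enumerate}
Then, for very general $w$, every such curve $C$ satisfies $(L+\mu B)\cdot C\geq0$.
\end{proposition}

\begin{proof}
The curves of $G$ form countably many families. So we only need to consider a class in
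$\mathcal C$ for which there are a variety $T$, a dominant map $w\colon T\to W$, and a
family of curves $C_\tau\subset Z_{w(\tau)}$ of this class, $\tau\in T$. Replacing $T$
by $T\times\C^*$, we may assume that the family is stable under scaling of $w$. Let
$G_0$ be the closure of $\bigcup C_\tau$. In the total space
$\KK_0\subset G_0\times W$ of $\KK|_{G_0}$, let $\mathcal V$ be the closure of
$\bigcup C_\tau\times\{w(\tau)\}$. It is irreducible, and it dominates both $G_0$ and
$W$. Hence each fibre $\mathcal V_z$ is a closed cone of codimension at most $\dim G$
in $W$.

By (1) and base change, there are an integer $m>0$ and a dense open set
$\mathcal U\subset\mathcal U(G_0)$ with the following property. On
\[
\mathcal Y=\Big\{(z,y,\ww)\in G_0\times(\C^{q+1}\setminus0)\times\mathcal U\ :\
\sum y_iw_i\in\KK_z\Big\}
\]
there is a section $\omega$ of the pull-back of $mL$ which is a homogeneous polynomial
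of degree $m\mu$ in $y$ and is not identically zero. The map
\[
\varphi\colon\mathcal Y\to\KK_0,\qquad(z,y,\ww)\mapsto\Big(z,\sum y_iw_i\Big)
\]
is smooth, and its nonempty fibres are irreducible. Since $\mathcal V$ dominates $W$,
the set $\mathcal V'=\varphi^{-1}(\mathcal V)$ is nonempty and irreducible. The
complete curves $C_\tau\times\{(y,\ww)\}$ with $\sum y_iw_i=w(\tau)$ cover a dense
subset of it.

\emph{The order of vanishing $j$ of $\omega$ along $\mathcal V'$ is at most $m\mu$.}
Indeed, since $q+1>\dim G$, every linear map $\C^{q+1}\to W$ sends some nonzero vector
into the cone $\mathcal V_z$. Thus $\mathcal V'$ maps onto $G_0\times\mathcal U$. At a
general point $(z,y,\ww)$ of $\mathcal V'$, the variety $\mathcal Y$ is therefore
smooth, and $\omega(z,\cdot,\ww)$ is a nonzero polynomial of degree $m\mu$. This
proves the claim.

For $v\in\KK_z$, the translation $w_0\mapsto w_0+v$ preserves the equation of
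$\mathcal Y$. So the term of degree $j$ in the Taylor expansion of
$v\mapsto\omega(z,y,w_0+v,w_1,\dots,w_q)$ is a global section $\omega_j$ of
$\Sym^j\KK^\vee\otimes\OO(mL)$ on $\mathcal Y$.

\emph{The section $\omega_j$ does not vanish identically on $\mathcal V'$.} By generic
smoothness of $\mathcal V\to G_0$, the fibre $\KK_z$ surjects onto the normal space of
$\mathcal V$ in $\KK_0$ at a general point. At a general point of $\mathcal V'$ we
have $y_0\neq0$, and $d\varphi$ sends the translation by $v$ to $y_0v$. So the
translations surject onto the normal space of $\mathcal V'$. The leading term of
$\omega$ is a nonzero form of degree $j$ on this normal space, and $\omega_j$ is its
pull-back.

Now restrict $\omega_j$ to a very general curve $C_\tau\times\{(y,\ww)\}$. We get a
nonzero map $\Sym^j\KK\to\OO(mL)$ on the normalization of $C_\tau$. By (2),
$(mL+jB)\cdot C_\tau\geq0$. The result follows, as $j\leq m\mu$ and $B$ is nef.
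\end{proof}

\subsection{Reduction to the model situation}\label{sse:move}

\begin{lemma}\label{lem:move}
Let a connected algebraic group act compatibly on $G$, $E$ and $W$, and preserve $L$
up to isomorphism. Let $G_0$ be a subvariety whose translates cover $G$, and let
$q\geq\dim G_0+\rho$. Assume that, for $\ww$ in a set of positive measure, $Z_\ww(G)$
is irreducible and carries a nonzero section of a positive multiple of $L+\mu\eta$.
Then $L+\mu\eta$ is effective over $G_0$.
\end{lemma}

\begin{proof}
Suppose not. Let $\mathcal N$ be the set of tuples which lie outside
$\mathcal U(G_0)$, or for which some multiple has a nonzero section on $Z_\ww(G_0)$.
It is a countable union of proper closed sets. Choose $\ww\notin\mathcal N$ as in the
statement, with a section $\omega$ on $Z_\ww(G)$. For very general $g$ in the group,
$g^{-1}\ww\notin\mathcal N$. On the other hand, $Z_\ww(G)$ maps onto $G$, so the image
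of $\{\omega\neq0\}$ contains a dense open subset of $G$. This subset meets $gG_0$ for
general $g$. Hence $\omega$ is nonzero on $Z_\ww(gG_0)\simeq Z_{g^{-1}\ww}(G_0)$, a
contradiction.
\end{proof}

\subsection{An estimate for random matrices}
A Gaussian matrix is called \emph{standard} if its entries are independent centred
complex Gaussian variables of variance $1$.

\begin{lemma}\label{lem:matrix}
Let $P$ be a standard Gaussian $\rho\times N_0$ matrix, where $1\leq N_0\leq\rho$, and
put $p=\rho-N_0+1$. Let $\Gamma$ be an independent random positive definite
$\rho\times\rho$ matrix, with finite moments of all orders. Put $\Xi=P^*\Gamma^{-1}P$.
Let $\EE'$ be the expectation for the probability with density proportional to
$\det\Gamma\,\det\Xi$.
\begin{enumerate}
\item For a function $f$ of $\Gamma$, one has
$\EE'f=\EE[f\,e_{p-1}(\Gamma)]/\EE\,e_{p-1}(\Gamma)$.
\item If $\EE'(\tr\Gamma)^p\leq T^p$ and $0<12\,tT\leq p^2$, then
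\[
\EE\big[\det\Gamma\,\det(\Xi-t)\,\mathbf 1_{\leq1}\big]>0,
\]
where $\mathbf 1_{\leq1}$ indicates that $\Xi-t$ has at most one negative eigenvalue.
\end{enumerate}
\end{lemma}

\begin{proof}
We first fix $\Gamma$. For a subspace $\Pi\subset\C^\rho$, let $\Gamma_\Pi$ be the
restriction to $\Pi$ of the Hermitian form $\Gamma$. The mean of $\det\Gamma_\Pi$ over
all $j$-planes is $\bar e_j=e_j(\Gamma)/\binom\rho j$. Jacobi's identity for
complementary minors reads
\[
\det\Gamma\,\det\Xi=\det(P^*P)\,\det\Gamma_{(\im P)^\perp}.
\]
The space $\im P$ is uniformly distributed and independent of $P^*P$, and
$\EE\det(P^*P)=\rho!/(p-1)!$. Hence
\begin{equation}\label{eq:norm}
\EE[\det\Gamma\,\det\Xi\mid\Gamma]=\frac{\rho!}{(p-1)!}\,\bar e_{p-1},
\end{equation}
which proves (1).

Let $P_1$ be $P$ without its first column, let $\Pi=(\im P_1)^\perp$, and let $g$ be
the projection of the first column to the $p$-plane $\Pi$. The entry
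$\chi=(\Xi^{-1})_{11}$ satisfies
\[
\chi^{-1}=g^*\Gamma_\Pi^{-1}g,\qquad
\chi\,\det\Gamma\,\det\Xi=\det(P_1^*P_1)\,\det\Gamma_\Pi .
\]
The first formula expresses the distance from the first column to $\im P_1$ for the
form $\Gamma^{-1}$. The second is Cramer's rule followed by Jacobi's identity. With
\eqref{eq:norm} and Newton's inequalities we get
$\EE'[\chi\mid\Gamma]=\bar e_p/(p\,\bar e_{p-1})\leq\tr\Gamma/(p\rho)$. By symmetry,
\begin{equation}\label{eq:trace}
\EE'\tr\Xi^{-1}\leq T/p .
\end{equation}

We now bound the $p$th moment of $\chi$. For a uniform unit vector $u\in\Pi$, the
Gaussian integral in polar coordinates gives
$\EE(u^*\Gamma_\Pi^{-1}u)^{-p}=\det\Gamma_\Pi$. Also $\EE|g|^{2-2p}=1/(p-1)!$. By
H\"older's inequality,
\[
\EE[\chi^{p-1}\mid\Gamma,P_1]\leq(\det\Gamma_\Pi)^{1-1/p}/(p-1)! .
\]
Moreover $(\det\Gamma_\Pi)^2$ is a diagonal matrix coefficient of $\Gamma$ in the
irreducible representation of highest weight $(2^p)$, whose character is
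$e_p^2-e_{p-1}e_{p+1}$. Its mean over $\Pi$ is thus
\[
\frac{(e_p^2-e_{p-1}e_{p+1})(\Gamma)}
{\binom\rho p^2-\binom\rho{p-1}\binom\rho{p+1}}\leq(p+1)\,\bar e_p^{\,2}.
\]
Using H\"older's inequality again, and then those of Newton and Maclaurin, we find
\[
\EE'[\chi^p\mid\Gamma]\leq\frac{p+1}{p!}\,\frac{\bar e_p^{\,2-1/p}}{\bar e_{p-1}}
\leq\frac{p+1}{p!}\Big(\frac{\tr\Gamma}\rho\Big)^p .
\]
The number $\|\Xi^{-1}\|^p$ is at most the trace of $\Xi^{-1}$ on $\Sym^p\C^{N_0}$.
This trace is $\binom\rho p$ times the mean of $(v^*\Xi^{-1}v)^p$ over unit vectors
$v$. By unitary invariance and Stirling's inequality,
\begin{equation}\label{eq:opnorm}
\EE'\|\Xi^{-1}\|^p\leq\binom\rho p\,\EE'\chi^p\leq\frac{p+1}{p!^2}\,T^p
\leq\Big(\frac{7.4\,T}{p^2}\Big)^p .
\end{equation}

Finally, let $x_1\geq x_2\geq\cdots$ be the eigenvalues of $t\,\Xi^{-1}$. Then
\[
\mathbf 1_{\leq1}\prod(1-x_i)\ \geq\ \exp\Big(-2\sum x_i\Big)-(4x_1/3)^p .
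\]
Indeed, if $x_1\leq3/4$, use that $1-x\geq\exp(-2x)$ on $[0,3/4]$. If $x_1>3/4$, the
left side is at least $\min(0,1-x_1)$, and the right side is at most $1/4-x_1$. By
Jensen's inequality, \eqref{eq:trace} and \eqref{eq:opnorm}, the expectation $\EE'$ of
the right side is at least $\exp(-p/6)-(7.4/9)^p>0$. This proves (2).
\end{proof}

\subsection{Positivity in the model situation}
We return to the notation of Section~\ref{sse:emb}. Put $q=\dim G+\rho\leq2rN-3$. It is
convenient to set $\la_0=\la_1$ and $\widehat H=\sum_{a=0}^k1/\la_a\leq2H$.

\begin{proposition}\label{prop:morse}
Let $t,\mu$ be positive rational numbers with
\[
12\,t\;\frac{cN}\delta\Big(4\widehat H+\frac{2r^2}\mu\Big)\leq(s+1)^2 .
\]
Then $\sigma-th+\mu\eta$ is effective over every subvariety $G_0\subset G$.
\end{proposition}

\begin{proof}
Let $M_0\subset M$ be the image of $G_0$, of dimension $N_0$. If $N_0=0$, the class is
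ample on $G_0\times\PP^q$. So assume that $N_0\geq1$, and put $p=\rho-N_0+1\geq s+1$.
We apply Lemma~\ref{lem:move} to $M_0\times Y$ and $\widetilde W$, with $\GL(V)$ acting
on $Y$ only. Let $M_1\to M_0$ be a resolution of singularities, and let
$Z\subset M_1\times Y\times\PP^q$ be the zero locus of a general
$\ww\in\widetilde W^{q+1}$. It is smooth by Bertini's theorem. It is connected, because
its fibres over $M_1\times Y$ are nonempty linear spaces. It maps birationally onto
$Z_\ww(M_0\times Y)$. It is thus enough to show that $\sigma-th+\mu\eta$ is big on $Z$
for a set of $\ww$ of positive measure.

Hermitian products on $V$ and $\C^{q+1}$ induce metrics on all our line bundles. Over
the open set of $M_1$ which maps isomorphically into the smooth locus of $M_0$, use the
K\"ahler metric given by the curvature of $h+\sigma+\mu\eta$. Write a tangent vector
as $(u,v)$, with $u$ tangent to $M_1$ and $v$ tangent to $Y\times\PP^q$. The curvature
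form $\theta$ of $\sigma-th+\mu\eta$ is then $|v|^2-t|u|^2$. By the holomorphic Morse
inequalities~\cite{Dem85}, our class is big on $Z$ if
\[
I(\ww)=\int_{Z(\leq1)}\theta^{\dim Z}>0,
\]
where $Z(\leq1)$ is the set where $\theta|_Z$ has at most one negative eigenvalue. Give
$\widetilde W^{q+1}$ the Gaussian measure for which, in orthonormal coordinates, the
coefficients are independent and those involving the monomial $x^\alpha$ of degree
$\delta_i$ have variance $\delta_i!/\alpha!$. It is invariant under the unitary groups
of the three factors $\PP(V)$, $Y$, $\PP^q$ separately. We prove that $\EE I>0$.

Fix a point $(x,(S_{j+1}),y)$, and an orthonormal basis $(\epsilon_a)_{a\geq0}$ of $V$
adapted to the flag, so that $\epsilon_0,\dots,\epsilon_k$ span $S$. The tangent space
of $Y$ is the orthogonal sum of the directions fixing $S$ and of $\Hom(S,V/S)$. On the
latter, $|v|^2=\sum_a\la_a|v(\epsilon_a)|^2$. Condition on the vanishing of the section
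at our point. Its derivative is a matrix with rows indexed by $(i,a)$, for
$1\leq i\leq c$ and $0\leq a\leq k$. Divide the row $(i,a)$ by $\sqrt{\delta_i}$. In
orthonormal bases we obtain a matrix $(P,\Phi)$, where $P$ acts on $u$ and $\Phi$ on
$v$. Expanding the section to first order, we see that:
\begin{itemize}
\item $P$ is a standard Gaussian $\rho\times N_0$ matrix;
\item $\Phi$ vanishes on the directions of $Y$ fixing $S$;
\item the column of $\Phi$ for the direction $\epsilon_a\mapsto\epsilon_b$, with
$a\leq k<b$, has entries $A_{ib}/\sqrt{\delta_i\la_a}$ in the rows $(i,a)$, and zero
elsewhere;
\item the $l$th column for $\PP^q$ has entries $B_{(i,a),l}/\sqrt{\delta_i\mu}$.
\end{itemize}
Here $A$ and $B$ are standard Gaussian, of sizes $c\times(\dim V-r)$ and
$\rho\times q$. The matrices $P,A,B$ and the value of the section involve disjoint
sets of coefficients, so they are independent.

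Put $\Gamma=\Phi\Phi^*$, which is almost surely invertible, and
$\Xi=P^*\Gamma^{-1}P$. The tangent space of $Z$ is the sum of $\ker\Phi$ and of the
graph of $u\mapsto-\Phi^*\Gamma^{-1}Pu$. These are orthogonal for both the metric and
$\theta$. On $\ker\Phi$ the two forms agree. On the graph, their matrices are $\Xi+1$
and $\Xi-t$. The real Jacobian of $(P,\Phi)$ is
$\det(PP^*+\Gamma)=\det\Gamma\,\det(\Xi+1)$. By the Kac--Rice formula (the coarea
formula on the incidence variety, see~\cite[Theorem 5.3]{Let}), $\EE I$ is therefore a
positive multiple of
\[
\EE\big[\det\Gamma\,\det(\Xi-t)\,\mathbf 1_{\leq1}\big].
\]

It remains to check the hypothesis of Lemma~\ref{lem:matrix}(2). With Hilbert--Schmidt
norms,
\[
\delta\tr\Gamma\leq\widehat H\,|A|^2+|B|^2/\mu .
\]
Under $\EE'$, the law of $(A,B)$ is weighted by $e_{p-1}(\Gamma)$, by~\eqref{eq:norm}.
This weight is the sum of the squared moduli of the minors of order $p-1$ of $\Phi$.
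Each minor is homogeneous in $A$ and in $B$, of degrees at most $p-1$. So the laws of
$|A|^2$ and $|B|^2$ become mixtures of Gamma laws, with shape parameters at most
$c(\dim V-r)+p-1$ and $\rho q+p-1$. A Gamma variable of shape $a$ has $L^p$-norm at
most $a+(p-1)/2$. As $p-1<\rho$, the $L^p$-norms of $|A|^2$ and $|B|^2$ are at most
\[
c(2N+2+r/2)\leq4cN\qquad\text{and}\qquad\rho(q+3/2)\leq2cr^2N .
\]
Lemma~\ref{lem:matrix} thus applies with $T=cN(4\widehat H+2r^2/\mu)/\delta$.
\end{proof}

\subsection{End of the proof}
We begin with a version that has an additional hypothesis.

\begin{theorem}\label{thm:precise}
The conclusion of the Main Theorem holds if
$\delta>\max\big(768\,\Delta(\la),\,2|\la|/\la_k\big)$.
\end{theorem}

\begin{proof}
Since $|\la|+\la_1\leq2|\la|$ and $\widehat H\leq2H$, there is a rational number
$\tau>|\la|+\la_1$ with
\[
\tau\leq\la_k\delta\qquad\text{and}\qquad192\,cN\tau\widehat H\leq\delta(s+1)^2 .
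\]
By the Cauchy--Schwarz inequality, $r^2\leq\tau\widehat H$. So
Proposition~\ref{prop:morse} applies with $t=2\tau$ and $\mu=\tau/2$. Let $\mathcal C$
be the set of classes on which $\sigma-\tau h$ is negative. By Lemma~\ref{lem:K},
$\KK\langle2h\rangle$ is nef on all curves with class in $\mathcal C$. By
Proposition~\ref{prop:diff}, if such a curve lies in a very general $Z_w$, then
$\sigma-th+2\mu h=\sigma-\tau h$ is nonnegative on it. So there is no such curve, and
$\sigma-\tau h$ is nef on $Z_w=\Flag_\la(T_X)$. Since $\sigma+h$ is ample,
$\mathcal L_\la=\sigma-(|\la|+\la_1)h$ is ample there. We conclude by
Theorem~\ref{thm:LN}.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
By Theorem~\ref{thm:LN}, we may replace $\la$ by a partition dominating it. We do this
in two steps.

If $s+1>192N$, put $b=\lceil ck/(192N)\rceil$. As $s+1\leq ck$, we have
$96N\leq ck/b\leq192N$. Add up the parts of $\la$ in consecutive groups of $b$, and
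discard the last group if it is incomplete. The new partition $\la'$ dominates $\la$.
It satisfies $|\la'|\leq|\la|$ and $H(\la')\leq H(\la)/b^2$, and its excess satisfies
\[
192N\geq s'+1\geq\frac{ck}b-N\geq\frac{95}{96}\cdot\frac{s+1}b .
\]
So we may assume that $s+1\leq192N$, at the cost of a factor $(96/95)^2$ in $\Delta$.

Next, as long as $s\geq c$ and $1/\la_k>2cH/(s+1)$, delete the last part. This
multiplies $H$ by less than $1-2c/(s+1)$, and $(s+1)^2$ by $(1-c/(s+1))^2$, so
$\Delta$ decreases. At the end we have $1/\la_k\leq2cH/(s+1)$, an inequality which is
automatic when $s<c$. Then $2|\la|/\la_k\leq4(s+1)\Delta/N\leq768\Delta$.

By Theorem~\ref{thm:precise}, it is therefore enough that $\delta\geq785\,\Delta(\la)$
for the original partition. This holds, because $\Delta(\la)\geq cNk^2/(ck)^2>1$.
\end{proof}

\section{Optimality of the degree bounds}\label{se:opt}

From now on $M=\PP^N=\PP(V)$, except in Section~\ref{sse:upper}. We record two
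elementary inequalities. For $c\geq2$ and $j\geq1$, expanding $(c-2)(j-1)\geq0$ gives
\begin{equation}\label{eq:room}
n-j\geq N-\tfrac12c(j+1)-1 .
\end{equation}
For a list $\gamma$ of nonnegative numbers, expanding $e_1e_m$ gives
\begin{equation}\label{eq:elem}
\big(e_1(\gamma)-m\max\gamma\big)\,e_m(\gamma)\leq(m+1)\,e_{m+1}(\gamma)
\leq e_1(\gamma)\,e_m(\gamma).
\end{equation}

\subsection{Intersection numbers}\label{sse:int}
We view $G$ as $\Flag_\la(Q)$. Let $\zeta=\sigma-\la_1h$ be the corresponding
tautological class, so that $\mathcal L_\la=\zeta-|\la|h$. Let $u=(u_1,\dots,u_k)$ be
the Chern roots of the dual of the largest tautological subbundle $U=S/\OO(-1)$. We use
the same letters on $\mathbf F=\Flag_\la(V)$. As smooth bundles,
$V\simeq Q\oplus\OO(-1)$. So $G$ is identified with the zero locus of a transverse
section of $\Hom(U,\OO(-1))$ on $\PP^N\times\mathbf F$, and
\begin{equation}\label{eq:classG}
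\int_G\alpha=\sum_{l=0}^k\int_{\PP^N\times\mathbf F}(-h)^l\,e_{k-l}(u)\,\alpha
\end{equation}
for every polynomial $\alpha$ in the tautological classes. For a symmetric polynomial
$\alpha(u)$, put
\[
\langle\alpha\rangle_l=\int_{\mathbf F}\exp(\zeta)\,e_{k-l}(u)\,\alpha\ \Big/
\int_{\mathbf F}\exp(\zeta)\,e_k(u).
\]

\begin{lemma}\label{lem:schur}
Let $s_\nu$ be the Schur polynomial of a partition $\nu$ with $\nu_1\leq c$ and at most
$k$ parts. Write $(a,b)$ for the box in row $a$ and column $b$. Then
\[
\langle s_\nu\rangle_0=s_\nu\Big(\frac1{\la_1},\dots,\frac1{\la_k}\Big)
\prod_{(a,b)\in\nu}(N-k+a-b),\qquad
0\leq\langle s_\nu\rangle_l\leq\frac1{l!}\Big(\frac{|\la|}{n-k+1}\Big)^l
\langle s_\nu\rangle_0 .
\]
Each factor $N-k+a-b$ lies between $n-k+1$ and $N$.
\end{lemma}

\begin{proof}
On the variety of flags of dimensions $1,\dots,k$ in $V$, the integral of $f(u)$ is, up
to a fixed sign, the coefficient of $\prod u_a^N$ in $f(u)\prod_{a<b}(u_a-u_b)$;
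see~\cite{DP}. For any partition $\nu$ with at most $k$ parts, the integral of
$\exp(\sum\la_au_a)\,s_\nu(u)$ is thus, up to this sign,
\[
\det\Big(\frac{\la_b^{\,N-k+a-\nu_a}}{(N-k+a-\nu_a)!}\Big)_{a,b}.
\]
If the $\la_a$ are distinct, the bialternant formula now gives
\[
\int_{\mathbf F}\exp(\zeta)\,s_\nu\ \Big/\int_{\mathbf F}\exp(\zeta)
=s_\nu(\la^{-1})\prod_{(a,b)\in\nu}(N+1-k+a-b).
\]
In general, replace $\la_a$ by $\la_a+\varepsilon(k-a)$ and let $\varepsilon\to0$. The
terms of lowest order in $\varepsilon$ of the two integrals are the same nonzero
multiple of the corresponding integrals over $\mathbf F$. So the formula still holds.

Since $e_ks_\nu=s_{\nu+(1^k)}$, the first assertion follows. By Pieri's rule, the
partitions occurring in $e_{k-l}s_\nu$ are obtained from $\nu+(1^k)$ by removing $l$
boxes. Each of these boxes contributes a factor at least $n-k+1$. Finally
$e_{k-l}(\la^{-1})/e_k(\la^{-1})=e_l(\la)\leq|\la|^l/l!$.
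\end{proof}

For Theorem~B we shall iterate the construction of Section~\ref{sse:setting}. Start
from $(G^{(0)},E^{(0)},W^{(0)})=(G,E,W)$, and define
\[
G^{(i+1)}=G^{(i)}\times\PP^{q_i},\qquad E^{(i+1)}=E^{(i)}\boxtimes\OO(1),\qquad
W^{(i+1)}=(W^{(i)})^{q_i+1},
\]
where $q_i=\dim G^{(i)}+\rho\leq2^{i+1}rN$. On $G^{(i)}$, let $\bar\eta$ be the sum of
the hyperplane classes of the $i$ added factors, and let $\bar q$ be the sum of their
dimensions. For $i=0$ both are zero. Given $\mu>0$, extend the brackets by
\[
\langle\bar\eta^{\,j}\alpha\rangle_l=\bar q(\bar q-1)\cdots(\bar q-j+1)\,\mu^{-j}
\langle\alpha\rangle_l .
\]
Let $\epsilon_m$ be the $m$th elementary symmetric function of the $\rho$ classes
\begin{equation}\label{eq:roots}
\bar\eta/d_j,\qquad(u_a+\bar\eta)/\delta_j\qquad(1\leq j\leq c,\ 1\leq a\leq k).
\end{equation}
It is a nonnegative combination of classes $\bar\eta^{\,j}s_\nu(u)$ with
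$\nu_1\leq c$. The top Chern class of $E^{(i)}$ is a positive multiple of
$\sum_mh^{\rho-m}\epsilon_m$. Put
\[
B_m=\langle\epsilon_m\rangle_0,\qquad
\phi_m=\sum_{l=0}^k(-1)^l\langle\epsilon_{m+l}\rangle_l .
\]
Let $Z\subset G^{(i)}$ be the zero locus of a transverse section of $E^{(i)}$. By
\eqref{eq:classG} and Lemma~\ref{lem:schur}, there is a constant $C_Z>0$ such that, for
all $a,m\geq0$,
\begin{equation}\label{eq:phi}
\int_Z\exp(\zeta+\mu\bar\eta)\,h^a=C_Z\,\phi_{s+a},\qquad
|\phi_m-B_m|\leq\sum_{l\geq1}\frac1{l!}\Big(\frac{|\la|}{n-k+1}\Big)^lB_{m+l}.
\end{equation}

\subsection{The upper bound in Theorem A}\label{sse:upper}
Let $p_*$ be the largest $p\leq s+1$ such that $p\leq R\,\ell_{n+p-1}$. It exists, since
$R\ell_n\geq1$. For $0\leq j\leq k$, put
\[
p_j=cj-n+1,\qquad T_j=\sum_{i>j}\la_i .
\]
By the Main Theorem and Theorem~\ref{thm:LN}, it suffices to find $\la'$ dominating
$\la$, of excess $p'-1\geq0$, with $|\la'|\leq|\la|$ and
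$p'^2/(cH(\la'))\geq\Sigma/9$. Indeed, we then have $\Delta(\la')\leq9D(\la)$. The
bound $7201\,D(\la)$ follows, because $\Sigma\leq c|\la|$ gives $D(\la)>1$.

Let $z=p_*/R$, and let $j$ be the number of parts of $\la$ that are at least $z$. Then
$p_j\geq p_*$. By maximality of $p_*$, every term of $\Sigma$ is at most
$(p_*+1)/R\leq2z$. Hence $\Sigma\leq2zp_j+cT_j$.

Suppose first that $T_j\geq z$ or $cT_j\leq zp_j$. Let $\la'$ consist of
$\la_1,\dots,\la_j$ followed by $\lfloor T_j/z\rfloor$ parts equal to $z$. Then
$p'=p_j+c\lfloor T_j/z\rfloor$, so that $\Sigma\leq3zp'$. Also
$cH(\la')\leq R+p'/z\leq2p'/z$. Thus $p'^2/(cH(\la'))\geq\Sigma/6$.

Otherwise, take $\la'=(\la_1,\dots,\la_j,T_j)$. Then $p'\geq c$ and $\Sigma\leq3cT_j$.
Also $cH(\la')\leq2p_j/z+c/T_j\leq3c/T_j$. Thus $p'^2/(cH(\la'))\geq\Sigma/9$.\qed

\subsection{The lower bound in Theorem A}
In the next three lemmas, $X\subset\PP^N$ is any smooth complete intersection of $c$
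hypersurfaces of the same degree $\delta+1\geq2$.

\begin{lemma}\label{lem:tail}
Assume that $\Sym^\la\Omega_X$ is ample. Let $1\leq j\leq k$ with $j<n$ and
$2c\delta T_j\leq(n-j)|\la|$, and put $\la'=(\la_1,\dots,\la_j)$. Let $\zeta'$ be the
class $\zeta$ for $\la'$. Then $\zeta'-\frac12|\la|h$ is nef on $\Flag_{\la'}(T_X)$.
\end{lemma}

\begin{proof}
Let $f\colon C\to X$ be a nonconstant map from a smooth curve. Let
$\mu_1\leq\dots\leq\mu_n$ be the Harder--Narasimhan slopes of $f^*(\Omega_X(1))$,
repeated according to rank and divided by $\deg f^*h$. In characteristic zero, the
minimal slope of the $\la$th Schur power is $\sum\la_i\mu_i$. So
$\sum\la_i\mu_i\geq|\la|$. By adjunction, $\sum\mu_i=c\delta-1$. As
$(\bigwedge^j\Omega_X)(j+1)$ is globally generated, $\mu_1+\dots+\mu_j\geq-1$.
Chebyshev's sum inequality gives
\[
\sum_{i>j}\la_i\mu_i\leq\frac{T_j}{n-j}\sum_{i>j}\mu_i\leq\frac{c\delta T_j}{n-j}
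\leq\frac{|\la|}2 .
\]
Hence $\sum_{i\leq j}\la_i\mu_i\geq|\la|/2$. A quotient of rank $i$ has normalized
degree at least $\mu_1+\dots+\mu_i$. So $\zeta'-\frac12|\la|h$ is nonnegative on every
lift of $f$ to the flag bundle. It is also ample on the fibres.
\end{proof}

\begin{lemma}\label{lem:curve}
If $cj<n$, there is a curve in $X$ on which $T_X(-1)$ has a trivial subbundle of rank
$j$.
\end{lemma}

\begin{proof}
Let $S_0\subset V$ be a general $j$-plane. The points of $X$ where the affine tangent
space contains $S_0$ are cut out by $cj$ forms of degree $\delta$, so they contain a
curve $C$. As $\PP(S_0)$ is transverse to $X$, it does not meet $C$. Hence
$S_0\otimes\OO_C$ is a subbundle of $T_X(-1)|_C$.
\end{proof}

\begin{lemma}\label{lem:var}
Assume that $\zeta-th$ is nef on $\Flag_\la(T_X)$, with $t>0$. If $m\geq s$ and
$\phi_m,\phi_{m+1}>0$, then
$\phi_{m+1}/\phi_m-\phi_{m+2}/\phi_{m+1}\leq1/t$.
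\end{lemma}

\begin{proof}
The numbers $\frac{t^l}{l!}\int\exp(\zeta-th)\,h^{m-s+l}$ are nonnegative. After
normalization, they define the law of a random integer $l\geq0$. By \eqref{eq:phi}, we
have $\EE\,l=t\phi_{m+1}/\phi_m$ and $\EE\,l(l-1)=t^2\phi_{m+2}/\phi_m$. The inequality
says that the variance of $l$ is nonnegative.
\end{proof}

\begin{proof}[Proof of the lower bound]
Put $K=10^8$ and $\varepsilon=10^{-11}$. We show that $\varepsilon_0=\varepsilon^2/24$
works. Write $D=D(\la)$. We may assume that $\varepsilon_0D\geq1$. It is enough to find
$\delta\geq\lfloor\varepsilon_0D\rfloor$ such that $\Sym^\la\Omega_X$ is not ample in
degree $\delta+1$. Put $\Lambda=R\ell_n$ and $k_0=\lceil n/c\rceil$, so that
$\ell_n=\la_{k_0}$. We have
\[
1\leq p_*\leq\Lambda\leq n,\qquad R\Sigma\geq\max(1,p_*^2/2).
\]

\emph{First case: $R\Sigma\geq\varepsilon^2\Lambda^2$.}
Let $j=k_0-1$, so that $cj<n$. The number $cT_j$ is the sum of the $\ell_m$ with
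$m>cj$. At most $\Lambda$ of these have $m\leq n$, since they all equal $\ell_n$. At
most $\Lambda$ of them have $n<m<n+p_*$. The others are terms of $\Sigma$. Hence
\[
cT_j\leq2\Lambda^2/R+\Sigma\leq3\Sigma/\varepsilon^2 .
\]
If $j=0$, then $N\leq2c$ and $D\leq6/\varepsilon^2$, which we have excluded. So
$j\geq1$, and then $c<n$ and $n-j>n/2>N/4$. For $\delta=\lfloor\varepsilon_0D\rfloor$
we get $2c\delta T_j\leq N|\la|/4$. If $\Sym^\la\Omega_X$ were ample,
Lemma~\ref{lem:tail} would apply. But the curve of Lemma~\ref{lem:curve} lifts to a
curve on which $\zeta'$ has degree zero. This is a contradiction.

\emph{Second case: $R\Sigma<\varepsilon^2\Lambda^2$.}
Put $m_0=\lceil\sqrt{2R\Sigma}\,\rceil$. Then
\[
2R\Sigma\leq m_0^2\leq8R\Sigma,\qquad p_*\leq m_0\leq3\varepsilon\Lambda
\leq3\varepsilon N .
\]
Let $j\leq k$ be the largest index with $p_j\leq p_*$. We have $j\geq k_0$: otherwise
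$\ell_{n+p_*}=\ell_n$, and the maximality of $p_*$ gives $p_*+1>\Lambda$. For $i>j$ we
have $p_i>c$ and $p_i>R\la_i$. So the $c$ terms of $\Sigma$ with $p_i-c<p\leq p_i$ add
up to at least $c\la_i/2$. Thus $cT_j\leq2\Sigma$. Moreover $c(j+1)=N+p_j-1$, so
$n-j\geq N/3$ by \eqref{eq:room}.

Let $\delta=\lfloor D/K\rfloor\geq D/(2K)$, and suppose that $\Sym^\la\Omega_X$ is
ample. Since $2c\delta T_j\leq4N|\la|/K$, Lemma~\ref{lem:tail} shows that
$\zeta'-\frac12|\la|h$ is nef. From now on, $B_m$ and $\phi_m$ refer to the partition
$\la'=(\la_1,\dots,\la_j)$, of excess $p_j-1<m_0$, and to $i=0$. Put
$\kappa=NR/\delta$. Then $|\la|\kappa=R\Sigma D/\delta$, so
\begin{equation}\label{eq:kappa}
Km_0^2/8\leq|\la|\kappa\leq Km_0^2 .
\end{equation}

By Lemma~\ref{lem:schur}, $B_m$ lies between $(N/3\delta)^m$ and $(N/\delta)^m$ times
$e_m(1/\ell_1,\dots,1/\ell_{cj})$. These $cj$ numbers have sum at most $2R$, because
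$p_j\leq p_*$ and $\ell_{cj}\geq p_*/R$. The first $n$ of them have sum $R$ and maximum
$R/\Lambda$. By \eqref{eq:elem},
\[
B_m\leq\frac{(2\kappa)^m}{m!}\quad\text{for all }m,\qquad
B_m\geq\frac{(\kappa/6)^m}{m!}\quad\text{for }m\leq\Lambda/2 .
\]

The sequence $(B_m)$ is log-concave. To see this, note that $e_j(u)$ is the class of
$\mathbf F_0=\Flag_{\la'}(\C^N)$. Let $g=\dim\mathbf F_0$. Up to a constant factor,
$\delta^m(g-m)!\,B_m$ equals $\zeta'^{\,g-m}c_m(U^{\vee\oplus c})$. This is the
intersection number $\zeta'^{\,g-m}\eta^m$ on the zero locus of a general section of
$U^{\vee\oplus c}\boxtimes\OO(1)$ in $\mathbf F_0\times\PP^{cj}$. That locus is smooth
and connected, so the Khovanskii--Teissier inequalities~\cite[\S1.6]{Laz} apply. As
$B_0=1$, we deduce that, for $1\leq m\leq cj$,
\[
\frac{B_{m+1}}{B_m}\leq B_m^{1/m}\leq\frac{6\kappa}m,\qquad
\frac{B_{m_0+1}}{B_{m_0}}\geq\Big(\frac{B_{2m_0}}{B_{m_0}}\Big)^{1/m_0}
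\geq\frac\kappa{144\,m_0}.
\]
For $m\geq m_0$, \eqref{eq:phi} and \eqref{eq:kappa} now give
\[
|\phi_m-B_m|\leq\Big(\exp\Big(\frac{18|\la|\kappa}{Nm_0}\Big)-1\Big)B_m
\leq\big(\exp(54K\varepsilon)-1\big)B_m\leq B_m/3 .
\]
Let $m_1=7000\,m_0<n$. Summing Lemma~\ref{lem:var} over $m_0\leq m<m_1$, we obtain
\[
\frac{2m_1}{|\la|}\geq\frac{\phi_{m_0+1}}{\phi_{m_0}}-\frac{\phi_{m_1+1}}{\phi_{m_1}}
\geq\frac\kappa{288\,m_0}-\frac{12\kappa}{m_1}\geq\frac\kappa{576\,m_0}.
\]
So $|\la|\kappa<10^7m_0^2$, which contradicts \eqref{eq:kappa}.
\end{proof}

\begin{remark}\label{rem:hyp}
If $c=1$, then $k=n$ and $\det S^\vee=(d-1)h$ on $\Flag_\la(T_X)$. So
$\sigma-\la_k(d-1)h$ is nef, and $\Sym^\la\Omega_X$ is ample once
$d-1>2|\la|/\la_k$. Conversely, Lemma~\ref{lem:curve} with $j=n-1$ gives a curve on
which $\zeta=\la_k(d-2)h$. So ampleness forces $d-2>|\la|/\la_k$. Thus $d(N,1,\la)$ is
comparable to $|\la|/\la_k$.
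\end{remark}

\subsection{The sharp constant}
Consider a sequence of triples as in Theorem~B, and put $\Theta=c\la_kH$. Since
$\Theta\leq ck$, we have $N\to\infty$. By \eqref{eq:room}, eventually $n-k\geq N/3$.
Theorem~B follows, by passing to subsequences, from the next statement.

\begin{theorem}\label{thm:sharp}
Choose multidegrees along the sequence so that $cN|\la|H/\delta$ is bounded and
$(N-k)|\la|H\sum_j1/\delta_j$ has a limit $x$. If $x<j_s^2/4$, then eventually
$\Sym^\la\Omega_X$ is ample for generic $X$. If $x>j_s^2/4$, then eventually it is not
ample for any smooth $X$.
\end{theorem}

Put $\mu=|\la|\lceil\sqrt\Theta\,\rceil$. On $G^{(i)}$, consider the classes
\[
L_i(t)=\zeta+\mu\bar\eta-t|\la|h ,
\]
which are nef for $t=-1$ and ample for $t<-1$. Note that $L_0(1)=\mathcal L_\la$. Let
$Z^{(i)}\subset G^{(i)}$ be the zero locus of a very general element of $W^{(i)}$, and
put $v_i(t)=\int_{Z^{(i)}}\exp L_i(t)$. In the next two lemmas $i$ is fixed, and all
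estimates are taken along the sequence. Let
\[
\mathcal J(z)=\sum_{a\geq0}\frac{s!\,(-z)^a}{a!\,(s+a)!}=s!\,z^{-s/2}J_s(2\sqrt z).
\]
This function is positive on $(-\infty,j_s^2/4)$ and changes sign at $j_s^2/4$.

\begin{lemma}\label{lem:bessel}
After multiplication by suitable positive constants, $v_i(t)$ converges to
$\mathcal J(xt)$, uniformly on compact subsets of $\C$.
\end{lemma}

\begin{proof}
Let $\gamma$ be the list obtained from \eqref{eq:roots} by substituting
$u_a=(N-k)/\la_a$ and $\bar\eta=\bar q/\mu$. By Lemma~\ref{lem:schur}, we have
$B_m\leq3^me_m(\gamma)$ for all $m$, and $B_m\sim e_m(\gamma)$ for fixed $m$. We have
$\bar q=O(kN)$, $k^2\leq|\la|H$ and $k\la_k\leq|\la|$. Hence $r\bar q/\mu=o(NH)$, and
\[
|\la|\,e_1(\gamma)\to x,\qquad
|\la|\max\gamma=O\big(N|\la|/(\la_k\delta)\big)=O(1/\Theta).
\]
By \eqref{eq:elem}, $|\la|^ae_{s+a}(\gamma)/e_s(\gamma)$ tends to $s!\,x^a/(s+a)!$,
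and it is at most $C^a$ for a constant $C$. By \eqref{eq:phi},
$|\la|^a\phi_{s+a}/e_s(\gamma)$ has the same limit, and its absolute value is at most
$C^{a+1}$ for another constant $C$. Since
$v_i(t)=C_Z\sum_a(-t|\la|)^a\phi_{s+a}/a!$, the lemma follows.
\end{proof}

In the Main Theorem, each derivative costs $2h$. We now show that the true cost tends
to zero. Let $\KK^{(i)}$ be the kernel bundle of $(E^{(i)},W^{(i)})$.

\begin{lemma}\label{lem:cheap}
There is $\beta=O(1/\Theta)$ such that $\KK^{(i)}\langle2\beta h\rangle$ is nef on
every curve $C\subset Z^{(i)}$ with
\begin{equation}\label{eq:low}
(\sigma+\mu\bar\eta)\cdot C\leq3|\la|\,h\cdot C .
\end{equation}
\end{lemma}

\begin{proof}
Let $Y^{(i)}$ be the product of $Y$ with the $i$ added factors. The bundle $\KK^{(i)}$
is defined on all of $\PP^N\times Y^{(i)}$. It has a subbundle which is a sum of copies
of $\KK$, with quotient $E\otimes\mathcal M$, where $\mathcal M$ is the kernel of
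$H^0(\OO(\bar\eta))\otimes\OO\to\OO(\bar\eta)$. The bundles $E(-\delta)$ and
$\mathcal M(\bar\eta)$ are globally generated. Eventually
$\delta\geq3|\la|H\geq3|\la|/\la_k$. So Lemma~\ref{lem:K} extends as follows: on any
curve satisfying \eqref{eq:low}, if $Q^\vee\langle\beta h\rangle$ is nef, then so is
$\KK^{(i)}\langle2\beta h\rangle$. It remains to bound $Q^\vee$.

For this we apply Proposition~\ref{prop:diff} to $G'=\PP(Q)\times Y^{(i)}$. Let $\xi$
be the class of $\OO_{\PP(Q)}(1)$, let $q'=\dim G'+\rho$, and let $\eta'$ be the
hyperplane class of $\PP^{q'}$. The class $A=\sigma+\mu\bar\eta+|\la|\eta'$ is ample on
$Y'=Y^{(i)}\times\PP^{q'}$. Let $Z'\subset\PP^N\times Y'$ be the zero locus of a
general tuple, taken in the larger space built from $\widetilde W$. It is smooth and
connected, of dimension $g=O(kN)$.

Consider the globally generated bundle $\mathcal F=S^\vee(\bar\eta+\eta')$. Let
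$\hat c_m$ be the part of degree $m$ of
$\prod_{j=1}^c\sum_ac_a(\mathcal F)/\delta_j^a$. Up to a common positive factor, the
numbers $A^g$ and $A^{g-1}h$ on $Z'$ are $A^g\hat c_s>0$ and $A^{g-1}\hat c_{s+1}$ on
$Y'$. By Pieri's rule, $\hat c_1\hat c_s-\hat c_{s+1}$ is a nonnegative combination of
Schur classes of $\mathcal F$. Since $r/|\la|\leq2/\la_k$, the class
$\frac{2c}{\delta\la_k}A-\hat c_1$ is nef. So, on $Z'$,
\[
A^{g-1}h\leq\frac{2c}{\delta\la_k}\,A^g .
\]
Put $b=N\delta\la_k/(3cg)$. As $ck=O(N)$, we have $|\la|/b=O(1/\Theta)$. Let $m$ be
large and divisible, and let $j=mb$. The exact sequence
$0\to\Sym^jQ^\vee\to\Sym^jV^\vee\otimes\OO\to\Sym^{j-1}V^\vee\otimes\OO(1)$ gives
\[
h^0\big(Z',\Sym^jQ^\vee(mA)\big)\geq\binom{N+j-1}N
\Big(\frac Nj\,h^0(mA)-\big(h^0(mA+h)-h^0(mA)\big)\Big).
\]
Restrict to a hyperplane section and use asymptotic Riemann--Roch for the nef class
$A$. The last factor is at least
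\[
\frac{m^{g-1}}{g!}\Big(\frac Nb\,A^g-g\,A^{g-1}h\Big)+O(m^{g-2}),
\]
which is positive by the choice of $b$. So a multiple of $A+b\xi$ has a nonzero section
on $\PP(Q)\times_{\PP^N}Z'$. The product of the linear groups of the factors acts
transitively on $G'$, and preserves the larger space of sections. By
Lemma~\ref{lem:move}, $A+b\xi$ is effective over every subvariety of $G'$.

We apply Proposition~\ref{prop:diff} to $G'$ and $W^{(i)}$, with
$L=\sigma+\mu\bar\eta+b\xi$, with weight $|\la|$ on $\eta'$, with $B=2h$, and with the
classes satisfying \eqref{eq:low}. For a curve $C$ as in the statement, it shows that
$L+2|\la|h$, and hence $b\xi+5|\la|h$, is nonnegative on every curve of $\PP(Q)|_C$.
Thus $Q^\vee\langle\beta h\rangle$ is nef on $C$ for $\beta=5|\la|/b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Assume that $x>j_s^2/4$. Then $\mathcal J(xt)<0$ for some $t\in(0,1)$, so eventually
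$v_0(t)<0$. The number $v_0(t)$ is the same for all smooth $X$. If $L_0(1)$ were ample
on $\Flag_\la(T_X)$, then $L_0(t)$ would be ample too, a contradiction.

Assume that $x<j_s^2/4$. Choose a rational $\vartheta\in(0,1)$ with
$3\vartheta\,|x\mathcal J'(xt)|<\mathcal J(xt)$ on $[-1,1]$. We claim that, for fixed
$i$ and fixed rational $t\in[-1,1]$, eventually
\[
L_{i+1}(t)\text{ nef on }Z^{(i+1)}\quad\Longrightarrow\quad
L_i(t+\vartheta)\text{ nef on }Z^{(i)} .
\]
By Lemma~\ref{lem:bessel}, $v_{i+1}(t)+2\vartheta v_{i+1}'(t)>0$. This is the
inequality $A^g>gA^{g-1}A'$ for the nef classes $A=L_{i+1}(t)$ and
$A'=2\vartheta|\la|h$, where $g=\dim Z^{(i+1)}$. The variety $Z^{(i+1)}$ is a
projective bundle over $G^{(i)}$. By Siu's criterion~\cite[Theorem 2.2.15]{Laz}, the
class $A-A'=L_i(t+2\vartheta)+\mu\eta$ is big on it. As $G^{(i)}$ is homogeneous, with
$E^{(i)}$ and $W^{(i)}$ equivariant, Lemma~\ref{lem:move} shows that this class is
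effective over every subvariety of $G^{(i)}$.

A curve $C\subset Z^{(i)}$ with $L_i(t+\vartheta)\cdot C<0$ would satisfy
\eqref{eq:low}. Lemma~\ref{lem:cheap} and Proposition~\ref{prop:diff} would then give
\[
\big(L_i(t+2\vartheta)+2\mu\beta h\big)\cdot C\geq0 .
\]
But $2\mu\beta=O(|\la|/\sqrt\Theta)$ is eventually less than $\vartheta|\la|$. This
contradiction proves the claim.

Let $m=\lfloor2/\vartheta\rfloor+1$. The class $L_m(-1)$ is nef. Applying the claim $m$
times, we find that $L_0(t)$ is nef on $Z^{(0)}=\Flag_\la(T_X)$ for
$t=m\vartheta-1>1$. Hence $L_0(1)=\mathcal L_\la$ is ample there.
\end{proof}

\section{Applications in hyperbolicity}\label{se:hyp}

A compact complex manifold with $\bigwedge^k\Omega_X$ ample is $k$-infinitesimally
hyperbolic, by a result of Demailly (\cite[\S3]{Dem97}; see also~\cite[\S4]{Ete}). The
Main Theorem therefore lowers the degrees in Etesse's application.

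\begin{corollary}
Let $M$ be a complex projective manifold of dimension $N$, with a very ample line
bundle. If $c(k+1)\geq N$, the intersection $X$ of $c$ generic hypersurfaces of degrees
at least
\[
\frac{800\,c\,k^2N}{\big(c(k+1)-N+1\big)^2}
\]
is $k$-infinitesimally hyperbolic. In particular, every holomorphic map
$\C\times\mathbb B^{k-1}\to X$ has rank less than $k$ at every point.
\end{corollary}

For $M=\PP^N$ with $N$ large, Guo, Hou and Xie~\cite{GHX} obtain Kobayashi
hyperbolicity for almost every hypersurface of degree at least $2N-2$. The corollary is
of a different nature: it holds in any $M$, and on a Zariski open set of equations.

\end{document}
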